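\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sma}{\wedge}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\YY}{\mathsf{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator*{\colim}{colim}

\title[Collapsing the Adams--Novikov spectral sequence]{Finite complexes which collapse the Adams--Novikov spectral sequence}
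\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Davis and Mahowald, and later Behrens and Pemmaraju, found periodic self-maps which are predicted by complex cobordism but appear only after smashing with a finite complex with even cells. This raises the question of how much of the Adams--Novikov spectral sequence can be removed by such a smash factor. We show that everything above the $1$-line can be removed, for every spectrum and at every prime. Each homotopy class of filtration at least two is annihilated by a nonzero even finite complex, and each class on the $0$- or $1$-line becomes a permanent cycle. It follows that, up to an even smash factor, finite spectra are classified by $MU$-modules with a homotopy coaction and all Smith--Toda complexes exist. It also follows that the two sides of the telescope conjecture agree in the colimit over such factors.
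\end{abstract}

\maketitle
\tableofcontents

\begin{center}Keywords: stable homotopy, complex cobordism, $v_n$-periodicity, Steinberg module\end{center}

\section{Introduction}\label{sec:intro}

Fix a prime $p$. All spectra in this paper are $p$-local, including the complex cobordism spectrum $MU$. The Adams--Novikov spectral sequence, with
\[ E_2^{s,t}(Z)=\Ext^{s,t}_{MU_*MU}(MU_*,MU_*Z), \]
approximates the homotopy groups of a spectrum $Z$ by algebra. Its $0$-line consists of the primitives of $MU_*Z$, among which are the candidates for periodic self-maps. Recall that a finite spectrum $X$ has type $n$ if $K(n)$ is the first Morava $K$-theory which is nonzero on it. A self-map of $X$ which acts on $K(n)_*X$ as $v_n^k$ is called a $v_n^k$-self-map, and $k$ is its periodicity. The basic results on the accuracy of the approximation are the nilpotence and periodicity theorems \cite{DHS,HS}.

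\begin{thm}[Devinatz--Hopkins--Smith, Hopkins--Smith]\label{thm:DHS}
If $R$ is a ring spectrum, then every element in the kernel of $\pi_*R\to MU_*R$ is nilpotent. Every finite spectrum of type $n\geq1$ has a $v_n^k$-self-map for some $k\geq 1$.
\end{thm}

Both statements pass to an unspecified power. So does the general descent theorem of Burklund announced in \cite[\S\S1.4, 2]{BHLM}, which concerns homotopy classes up to iterated $p$-th powers.

The power cannot be avoided. Write $M_p(i_0,\dots,i_n)$ for a finite spectrum with $BP$-homology $BP_*/(p^{i_0},\dots,v_n^{i_n})$, and $V_p(n)$ for the Smith--Toda complex $M_p(1,\dots,1)$. Algebra predicts self-maps $v_1$ on $M_2(1)$, $v_2$ on $V_3(1)$ and $v_2^4$ on $M_2(1,4)$. The minimal ones are in fact $v_1^4$, $v_2^9$ and $v_2^{32}$ \cite{Adams,BP,BHHM}. Toda \cite{Toda} constructed $V_p(n)$ for $n\leq3$ and $p>2n$. Recently $V_p(4)$ has been constructed for $p\geq11$ \cite{Ang}, and a construction of each $V_p(n)$ at some prime depending on $n$ has been announced \cite{OAI}. At a fixed prime, however, the family stops: Nave \cite{Nave} showed that $V_p(\frac{p+1}{2})$ does not exist for $p\geq7$.

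There is a second way to improve the approximation, which is seen in examples. The spectrum $M_2(1)\sma C\eta$ has a $v_1^1$-self-map \cite{DM}, and $V_3(1)\sma(S^0\cup e^4\cup e^8)$ has a $v_2^1$-self-map for suitable attaching maps \cite{BP}. Guided by the first example, Bhattacharya and Egger \cite{BE} built $2$-local complexes with a $v_2^1$-self-map, with a view towards the telescope conjecture. They also asked how small the periodicity can be in general. In the two examples no power is taken. Instead, an obstruction is removed by a smash factor of the following kind.

\begin{defn}
An \emph{even complex} is a noncontractible finite spectrum $P$ with cells only in even dimensions. We put $\End P=DP\sma P$. If $x$ lies in $\pi_*Z$ or in $E_2^{*,*}(Z)$, then $x_P$ denotes its image under the map $Z\to Z\sma\End P$ given by the unit.
\end{defn}

Thus $\alpha_P$ is the adjoint of $\alpha\sma1_P$. The module $MU_*P$ is free and nonzero, so smashing with $P$ loses nothing in $MU$-homology and does not change the type of a finite spectrum.

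\begin{ques}
Which classes and differentials in the Adams--Novikov spectral sequence can be removed by smashing with an even complex?
\end{ques}

We give an answer which is independent of the prime, the height and the spectrum.

\begin{main}\label{main:collapse}
Let $Z$ be any spectrum.
\begin{enumerate}
\item[(a)] If $\alpha\in\pi_*Z$ has Adams--Novikov filtration at least $2$, then $\alpha_P=0$ for some even complex $P$.
\item[(b)] If $x\in E_2^{s,t}(Z)$ with $s\geq2$, then $x_P=0$ for some even complex $P$.
\item[(c)] If $x\in E_2^{s,t}(Z)$ with $s\leq1$, then for some even complex $P$ the class $x_P$ is represented by an element of $\pi_{t-s}(Z\sma\End P)$. In particular, every primitive of $MU_*Z$ becomes spherical.
\end{enumerate}
\end{main}

The bound $2$ is sharp. An element of a positive stable stem is annihilated by an even complex if and only if its filtration is at least $2$ (Proposition~\ref{prop:sharp}). For connective $Z$, the complex $P$ needed in (a), or for a primitive in (c), depends only on the degree of the class and not on $Z$ (Proposition~\ref{prop:uniform}).

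The theorem can be expressed through a single ring spectrum. List the countably many even complexes as $P_1,P_2,\dots$, with each occurring infinitely often, and let
\[ \EE=\colim_i\ \End(P_1\sma\dots\sma P_i). \]
Let $L_n^f\to L_n$ be the natural map from the finite to the ordinary chromatic localization.

\begin{cor}\label{cor:E}
Let $Z$ be any spectrum.
\begin{enumerate}
\item[(a)] The page $E_2^{s,*}(Z\sma\EE)$ vanishes for $s\geq2$, and there is a natural exact sequence
\[ 0\to E_2^{1,d+1}(Z\sma\EE)\to\pi_d(Z\sma\EE)\to E_2^{0,d}(Z\sma\EE)\to0. \]
\item[(b)] The spectra $\EE$ and $MU$ have the same Bousfield class.
\item[(c)] The map $L_n^fZ\sma\EE\to L_nZ\sma\EE$ is an equivalence for every $n$. Each class in the kernel of $\pi_*L_n^fZ\to\pi_*L_nZ$ is annihilated by an even complex, and for each $y\in\pi_*L_nZ$ some $y_P$ lifts to $\pi_*L_n^f(Z\sma\End P)$.
\end{enumerate}
\end{cor}

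The telescope conjecture is false for $n\geq2$ \cite{BHLS}. Part (c) says that each class which witnesses its failure disappears after smashing with a suitable finite complex of type $0$.

Our second theorem describes finite spectra up to even smash factors. Call an $MU$-module $M$ a \emph{homotopy comodule} if it is equipped with a module map $\psi:M\to MU\sma M$ which is counital and coassociative in the homotopy category of $MU$-modules. Here $MU$ acts on the left factor of the target, and no higher coherence is required. Call $M$ \emph{finite} if it is a compact $MU$-module. For a finite spectrum $X$, the module $MU\sma X$ is an example.

\begin{main}\label{main:descent}\leavevmode
\begin{enumerate}
\item[(a)] Let $X$ and $Y$ be finite spectra and $f:MU\sma X\to MU\sma Y$ a map of homotopy comodules. Then there are an even complex $P$ and a map $g:X\sma P\to Y\sma P$ with $MU\sma g=f\sma1_P$. If $f$ is an equivalence, so is $g$.
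\item[(b)] For every finite homotopy comodule $M$ there are an even complex $P$ and a finite spectrum $X$ such that $MU\sma X\simeq M\sma P$ as homotopy comodules.
\end{enumerate}
\end{main}

For example, every $MU_*MU$-comodule which is free of finite rank over $MU_*$ becomes the homology of a finite spectrum after tensoring with some $MU_*P$. The same holds for generalized Moore spectra, together with their self-maps.

\begin{main}\label{main:ST}
Let $I\subset MU_*$ be generated by a finite regular sequence of homogeneous elements, each invariant modulo its predecessors, and let $a\in MU_*$ be homogeneous and invariant modulo $I$. Then there are an even complex $P$, a finite spectrum $X$ and a map $v:\Sigma^{|a|}X\to X$ such that
\[ MU_*X\cong MU_*/I\otimes_{MU_*}MU_*P \]
as comodules and $MU\sma v$ is multiplication by $a$.
\end{main}

Take $I=I_n=(p,v_1,\dots,v_{n-1})$ and $a=v_n$. At every prime and height we obtain a type $n$ spectrum $X$ such that $BP_*X$ is free over $BP_*/I_n$ and concentrated in even degrees, and such that $v_n$ itself is realized on $BP_*X$ by a self-map. This map has periodicity $1$, so it attains the minimum asked about in \cite{BE}.

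\begin{rem}
We obtain no explicit bound on the size of $P$. The examples above show that $P$ cannot be omitted. We also do not claim that every finitely presented $MU_*MU$-comodule underlies a homotopy comodule.
\end{rem}

The complexes $P$ are smash products of summands of smash powers, cut out by idempotents of symmetric groups. This construction is due to J.~Smith (see \cite{HS} and \cite[Appendix~C]{RavOrange}), and Steinberg modules had earlier been used by Mitchell \cite{Mit} to build finite complexes. Hopkins and Ravenel used Smith's complexes to obtain a horizontal vanishing line at a fixed height \cite[Chapter~8]{RavOrange}. Passing to the spectra $X(m)$ in order to exploit a vanishing line is an idea from \cite{DHS}. Steinberg modules have been used to kill the cohomology of reductive groups since \cite{Hab,CPSK}.

The new ingredient is a link with local cohomology. The scheme of $n\times(n+1)$ matrices of rank $n$ has cohomological dimension $1$ in characteristic $p$ \cite{PS}, and an integral form of this fact was proved in \cite{LSW}. We show that this allows any Ext class of degree at least $2$ to be killed, and it is the reason that exactly two lines survive. The proofs of the three Main Theorems do not use Theorem~\ref{thm:DHS}.

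\subsection*{Organization of the paper}
Section~\ref{sec:St} constructs the Steinberg summands of an even complex. In Section~\ref{sec:Ext} we use them to annihilate Ext classes, and hence to raise the Adams filtration of a map by one. Section~\ref{sec:line} proves a vanishing line which shows that, over $X(m)$, finitely many such steps suffice.

These results are combined in Section~\ref{sec:collapse} to prove Main Theorem~\ref{main:collapse}. Main Theorems~\ref{main:descent} and~\ref{main:ST} are deduced in Sections~\ref{sec:descent} and~\ref{sec:ST}.

\section{Steinberg summands of even complexes}\label{sec:St}

Representations in this paper are rational representations of group schemes. Fix $n\geq1$, let $U=\Zp^n$ be the standard representation of $GL_n$, and put $\overline U=U/p$. For $r\geq1$ put
\[ q=p^r,\qquad \lambda_r=(q-1)\cdot(n-1,n-2,\dots,0),\qquad \ell=|\lambda_r|=(q-1)\tbinom n2. \]
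The \emph{Steinberg module} $\overline{\St}_r$ is the simple representation of $GL_n$ over $\Fp$ with highest weight $\lambda_r$. It coincides with both the Weyl module $\Delta(\lambda_r)$ and the induced module $\nabla(\lambda_r)$ \cite[II.3.18--19]{Jan}. Its restriction to the $r$-th Frobenius kernel of $SL_n$ is injective \cite[II.10.2]{Jan}.

\begin{lem}\label{lem:idem}
There is an idempotent $\varepsilon\in\Zp[\Sigma_\ell]$ with $\varepsilon\,\overline U^{\otimes\ell}\cong\overline{\St}_r$.
\end{lem}

\begin{proof}
The polytabloids of shape $\lambda_r$ are highest weight vectors of weight $\lambda_r$ in $\overline U^{\otimes\ell}$. The parts of $\lambda_r$ are distinct, so two of these vectors have nonzero inner product \cite[Lemma~10.4]{James}. The first gives a map $\Delta(\lambda_r)\to\overline U^{\otimes\ell}$. By contravariant duality the second gives a map $\overline U^{\otimes\ell}\to\nabla(\lambda_r)$. The composite is nonzero, and hence an isomorphism. Thus $\overline{\St}_r$ is a summand of $\overline U^{\otimes\ell}$.

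The map $\Fp[\Sigma_\ell]\to\End_{GL_n}(\overline U^{\otimes\ell})$ is surjective \cite{dCP}. The projection onto this summand therefore lifts to an idempotent of $\Fp[\Sigma_\ell]$, and then to one of $\mathbb Z_p[\Sigma_\ell]$. Since $\Q[\Sigma_\ell]$ is a product of matrix algebras over $\Q$, its idempotents are dense among those of $\Q_p[\Sigma_\ell]$. A sufficiently close approximation lies in $\Zp[\Sigma_\ell]$ and has the same reduction modulo $p$.
\end{proof}

\begin{notn}
Fix such an $\varepsilon$ for each $n$ and $r$. If $L$ is a vector bundle of rank $n$ over a $\Zp$-scheme or stack, put $\St_r(L)=\varepsilon L^{\otimes\ell}$. If $C$ is an even complex whose homology has rank $n$, let $\St_r(C)$ be the summand of $C^{\sma\ell}$ split off by $\varepsilon$.
\end{notn}

The $\Zp$-homology of $\St_r(C)$ is $\St_r(H_*C)$, which is nonzero, free and even. So $\St_r(C)$ is again an even complex.

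The next lemma is a version of a standard argument (compare \cite{Hab,CPSK}).

\begin{lem}\label{lem:reductive}
Let $\GG=GL_{n_1}\times GL_{n_2}$ over $\Zp$, and let $S_r$ be its representation $\St_r(\Zp^{n_1})\otimes\St_r(\Zp^{n_2})$. Let $M$ be any $\GG$-module and $c\in H^i(\GG,M)$ with $i>0$. Then $c$ maps to zero in $H^i(\GG,M\otimes\End S_r)$ for all large $r$.
\end{lem}

\begin{proof}
The module $M$ is the union of its finitely generated submodules, and cohomology commutes with filtered colimits. So it is enough to show that if $M$ is finitely generated and $r$ is large, then $H^i(\GG,M\otimes\End S_r)=0$ for all $i>0$.

Suppose first that $pM=0$, so that we may work over $\Fp$. Let $\lambda$ be the highest weight of $S_r$. For large $r$, the weight $\lambda+\mu$ is dominant for every weight $\mu$ of $M$. By the tensor identity and Kempf's vanishing theorem, $M\otimes\nabla(\lambda)$ then has a filtration with quotients $\nabla(\lambda+\mu)$. Hence
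\[ H^i(\GG,M\otimes\End S_r)=\Ext^i_{\GG_{\Fp}}(\Delta(\lambda),M\otimes\nabla(\lambda))=0 \]
by \cite[II.4.13]{Jan}. The case of a torsion module follows by induction on its length.

If $M$ is free, the vanishing for $M/p$ shows that $p$ acts surjectively on $H^i(\GG,M\otimes\End S_r)$. This group is finitely generated over $\Zp$ \cite[II.B]{Jan}, so it is zero. A general $M$ is an extension of a free module by a torsion module.
\end{proof}

\section{Annihilation of Ext classes}\label{sec:Ext}

Let $X(m)$ be the Thom spectrum of $\Omega SU(m)\to\Omega SU\simeq BU$, so that $MU=\colim X(m)$. In this section $R$ denotes either $MU$ or $X(m)$ with $m\geq2$. We use the following facts (see \cite[\S1]{DHS} and \cite[\S9.1]{RavOrange}). The ring spectrum $R$ is homotopy commutative. Its homology is polynomial on classes $b_i$ of degree $2i$, where $i\geq1$ for $MU$ and $1\leq i<m$ for $X(m)$. The Atiyah--Hirzebruch spectral sequence for $R_*R$ collapses, and $R_*R=R_*[b_i]$.

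Call an even complex $P$ \emph{$R$-free} if $R_*P$ is free on generators of even degree. This property passes to smash products, duals and nonzero summands. Give $R$ a minimal cell structure and let $C\neq S^0$ be a skeleton. The Atiyah--Hirzebruch spectral sequence for $R_*C$ injects into that for $R_*R$, so it collapses too. Hence $C$ and $C/S^0$ are $R$-free.

The ring $X(m)_*$ has elements of odd degree. To stay within commutative algebra, we use the even parts $A=R_{\ev}$ and $\Gamma=R_{\ev}R=A[b_i]$, which form a flat Hopf algebroid. Since $R_*R\otimes_{R_*}N=\Gamma\otimes_AN$, every $R_*R$-comodule $N$ is a $\Gamma$-comodule with the same cobar complex. We write $\Ext^s(N)$ for the cohomology of this complex, and we forget the internal grading. If $P$ is $R$-free, then
\[ R_*(Z\sma\End P)=R_*Z\otimes_A\End_A(R_{\ev}P),\qquad R_{\ev}\St_r(P)=\St_r(R_{\ev}P) \]
as comodules. No signs occur in the second formula, because the generators have even degree.

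\begin{thm}\label{thm:Ext}
Let $N$ be a $\Gamma$-comodule and $c\in\Ext^s(N)$ with $s\geq2$. Then there is an $R$-free even complex $P$ such that $c$ maps to zero in $\Ext^s(N\otimes_A\End_A(R_{\ev}P))$.
\end{thm}

The proof reduces to a universal example, which we study first. Its cohomology is controlled by the following result \cite[Theorem~1.2(2)]{LSW}.

\begin{thm}[Lyubeznik--Singh--Walther]\label{thm:LSW}
Let $\varphi$ be a matrix of indeterminates, and let $\mathfrak a\subset\mathbb Z[\varphi]$ be the ideal generated by its minors of a given size. If $j$ is not the height of $\mathfrak a$, then the local cohomology module $H^j_{\mathfrak a}(\mathbb Z[\varphi])$ is a $\Q$-vector space.
\end{thm}

Fix $n\geq1$ and $h\geq0$. Let $\YY$ be the $\Zp$-scheme of triples of matrices $(x,\varphi,e)$ such that
\[ 0\longrightarrow\cO\xrightarrow{\ x\ }\cO^{n+1}\xrightarrow{\ \varphi\ }\cO^n\longrightarrow0 \]
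is exact and $e:\cO^{n+1}\to\cO$ satisfies $ex=p^h$.

\begin{lem}\label{lem:cd}
For every quasi-coherent sheaf $\cF$ on $\YY$, we have $H^j(\YY,\cF)=0$ for $j\geq2$.
\end{lem}

\begin{proof}
Let $\YY_0$ be the $\Zp$-scheme of $n\times(n+1)$ matrices $\varphi$ of rank $n$. It is the complement in affine space of the zero locus of the ideal $\mathfrak a$ of maximal minors, which has height $2$. For $j\geq2$, the group $H^j(\YY_0,\cO)=H^{j+1}_{\mathfrak a}(\Zp[\varphi])$ is a $\Q$-vector space by Theorem~\ref{thm:LSW}.

We claim that $H^j(\YY_0,\cF)$ is a $\Q$-vector space for all $j\geq2$ and all quasi-coherent $\cF$. We use descending induction on $j$. The induction starts because $\YY_0$ is separated and has a finite affine cover. As $\YY_0$ is quasi-affine, there is an exact sequence $0\to\cF'\to\mathcal G\to\cF\to0$ in which $\mathcal G$ is a direct sum of copies of $\cO$. Consider the exact sequence
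\[ H^j(\cF')\to H^j(\mathcal G)\to H^j(\cF)\to H^{j+1}(\cF')\to H^{j+1}(\mathcal G). \]
Its second, fourth and fifth terms are $\Q$-vector spaces, so $H^j(\cF)$ is divisible. This holds for every $\cF$, and in particular for $\cF'$. The image of $H^j(\cF')$ in $H^j(\mathcal G)$ is therefore a $\Q$-subspace. Thus $H^j(\cF)$ is an extension of two $\Q$-vector spaces, which proves the claim.

The kernel of $\varphi$ is generated by the vector $\delta(\varphi)$ of signed maximal minors, so $x=u\,\delta(\varphi)$ for a unique unit $u$. This identifies $\YY$ with the closed subscheme of $\YY_0\times\mathbb G_m\times\mathbb A^{n+1}$ defined by $u\,e\,\delta(\varphi)=p^h$. In particular $\YY\to\YY_0$ is affine. By the claim, for $j\geq2$ we get
\[ H^j(\YY,\cF)=H^j(\YY,\cF)\otimes\Q=H^j(\YY_\Q,\cF_\Q). \]
Over $\Q$ the element $ex$ is a unit. Adjoining the row $e$ to $\varphi$ then gives an isomorphism $\YY_\Q\cong GL_{n+1,\Q}$. This scheme is affine, so the last group vanishes.
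\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ext}]
\emph{Step 1: Reduction to one class.} The sequence of comodules $0\to A\to\Gamma\to\overline\Gamma\to0$ splits over $A$. For any comodule $N'$, the tensor product $\Gamma\otimes N'$ is isomorphic to an extended comodule, so it has no higher Ext groups. The double connecting map
\[ \Ext^{s-2}(\overline\Gamma\otimes\overline\Gamma\otimes N)\to\Ext^s(N) \]
is therefore surjective. Now $\Gamma$ is the union of the comodules $L=R_{\ev}C$, where $C$ runs over the skeleta of $R$. Put $V=R_{\ev}(C/S^0)$, so that we have an extension
\begin{equation}\label{eq:ext}
0\longrightarrow A\xrightarrow{\ x\ }L\longrightarrow V\longrightarrow0.
\end{equation}
Splicing \eqref{eq:ext} with its tensor product with $V$ gives a class $\theta\in\Ext^2(V^\vee\otimes V^\vee)$. For a large enough skeleton $C$, the class $c$ is the product of $\theta$ with an element of $\Ext^{s-2}(V\otimes V\otimes N)$. So it suffices to annihilate $\theta$.

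\emph{Step 2: The universal example.} Let $n$ be the rank of $V$. Rationally $C$ is a wedge of spheres, so there is a map $C\to S^0$ of degree $p^h$ on the bottom cell for some $h$. It induces a comodule map $e:L\to A$ with $ex=p^h$.

The group $\GG=GL_{n+1}\times GL_n$ acts on $\YY$ by change of basis. The quotient stack $[\YY/\GG]$ classifies exact sequences of vector bundles $0\to\cO\to\mathcal L\to\mathcal V\to0$, of ranks $1$, $n+1$ and $n$, together with a map $\mathcal L\to\cO$ which restricts to $p^h$ on $\cO$. Let $\mathcal M$ be the stack presented by $(A,\Gamma)$. Its quasi-coherent sheaves are the $\Gamma$-comodules, and their cohomology is $\Ext^*$. The sequence \eqref{eq:ext} and the map $e$ define a morphism
\[ f:\mathcal M\to[\YY/\GG]. \]
The class $\theta$ is the pullback of the corresponding class $\Theta\in H^2([\YY/\GG],\cF)$, where $\cF=\mathcal V^\vee\otimes\mathcal V^\vee$. The representation $S_r$ of Lemma~\ref{lem:reductive} defines a vector bundle on $[\YY/\GG]$, and
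\[ f^*S_r=\St_r(L)\otimes\St_r(V)=R_{\ev}\bigl(\St_r(C)\sma\St_r(C/S^0)\bigr). \]

\emph{Step 3: Annihilation of the universal class.} By Lemma~\ref{lem:cd}, the spectral sequence $H^i(\GG,H^j(\YY,\cF))\Rightarrow H^{i+j}([\YY/\GG],\cF)$ has only two rows. It gives an exact sequence
\[ H^2(\GG,H^0(\YY,\cF))\to H^2([\YY/\GG],\cF)\to H^1(\GG,H^1(\YY,\cF)), \]
which is natural in the equivariant sheaf $\cF$. Moreover $H^j(\YY,\cF\otimes\End S_r)=H^j(\YY,\cF)\otimes\End S_r$ as $\GG$-modules.

By Lemma~\ref{lem:reductive}, the image of $\Theta$ in the right-hand group vanishes after tensoring with $\End S_r$ for some $r$. The image of $\Theta$ in $H^2([\YY/\GG],\cF\otimes\End S_r)$ then comes from $H^2(\GG,H^0(\YY,\cF)\otimes\End S_r)$. By the same lemma, it vanishes after tensoring further with $\End S_{r'}$ for some $r'$. Pulling back along $f$, we see that
\[ P=\St_r(C)\sma\St_r(C/S^0)\sma\St_{r'}(C)\sma\St_{r'}(C/S^0) \]
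annihilates $\theta$.
\end{proof}

We now translate this into a statement about Adams filtration. Let $J$ be the fiber of $S^0\to R$, and write $J^s$ for $J^{\sma s}$. An element of $\pi_*Z$ has \emph{$R$-filtration at least $s$} if it lifts to $\pi_*(J^s\sma Z)$. For $R=MU$ this is the Adams--Novikov filtration. The cofiber sequences $J^{s+1}\to J^s\to R\sma J^s$ give the $R$-based Adams spectral sequence, with
\[ E_1^s=R_*(J^s\sma Z),\qquad E_2^s=\Ext^s(R_*Z). \]
Here $d_1=H\partial$, where $\partial:E_1^s\to\pi_{*-1}(J^{s+1}\sma Z)$ is the boundary map and $H$ is the Hurewicz map.

\begin{lem}\label{lem:raise}
Let $y\in\pi_*(J^s\sma Z)$ with $s\geq1$.
\begin{enumerate}
\item[(a)] If the class of $H(y)$ in $E_2^s$ is zero, then the image of $y$ in $\pi_*(J^{s-1}\sma Z)$ lifts to $\pi_*(J^{s+1}\sma Z)$.
\item[(b)] If $s\geq2$, then there is an even complex $P$ such that the image of $y_P$ in $\pi_*(J^{s-1}\sma Z\sma\End P)$ lifts to $\pi_*(J^{s+1}\sma Z\sma\End P)$.
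\end{enumerate}
\end{lem}

\begin{proof}
For (a), write $H(y)=d_1u$. Then $y-\partial u$ has zero Hurewicz image, so it lifts to $J^{s+1}\sma Z$. It has the same image as $y$ in $\pi_*(J^{s-1}\sma Z)$. Part (b) follows from (a) and Theorem~\ref{thm:Ext}.
\end{proof}

\section{A vanishing line for $X(m)$}\label{sec:line}

Lemma~\ref{lem:raise} raises the filtration of a class by one, at the cost of a complex $P$ whose size we do not control. To end this process we need a bound on the filtration which does not depend on that size. Such a bound holds for $R=X(m)$, which we fix in this section.

As for $MU$, the ring $R$ has an orientation $z\in R^2(\CP^m)$, and the two resulting orientations of $R\sma R$ are related by $z_R=z_L+b_1z_L^2+\dots+b_{m-1}z_L^m$. Consequently the coproduct of the $b_i$ is given by composition of truncated power series. In other words the Hopf algebroid $R_*R$ is split. Let $B=\Zp[b_1,\dots,b_{m-1}]$ be the graded Hopf algebra of functions on the group $G$ of series
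\[ z+b_1z^2+\dots+b_{m-1}z^m \pmod{z^{m+1}}. \]
Then $R_*R\otimes_{R_*}N=B\otimes N$ for every comodule $N$, and $\Ext^{s,t}(N)=H^{s,t}(G,N)$.

The reduced homology of $\CP^m$ is $R_*\otimes U$ with the diagonal action of $G$. Here $U$ is the dual of the representation $(z)/(z^{m+1})$. It is free of rank $m$ and lies in degrees $2,4,\dots,2m$. The group $G$ is unipotent, and the $b_i$ are matrix coefficients of $(z)/(z^{m+1})$, so $G$ is a closed subgroup of $SL(U)$.

\begin{prop}\label{prop:line}
Let $q=p^r$ and $P=\St_r(\CP^m)$. If $R_*Z$ vanishes in degrees below $\beta$, then
\[ \Ext^{s,t}(R_*(Z\sma\End P))=0\qquad\text{for}\quad t<2qs+\beta-(q-1)m^3. \]
\end{prop}

\begin{proof}
Put $W=\End\St_r(U)$. The group in question is $H^{s,t}(G,R_*Z\otimes W)$. Since $\St_r(U)$ is a summand of $U^{\otimes\ell}$ with $\ell=(q-1)\binom m2$, the module $W$ lies in degrees at least $-(2m-2)\ell\geq-(q-1)m^3$. We claim that
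\begin{equation}\label{eq:range}
H^{s,t}(G,N\otimes W)=0\qquad\text{for}\quad t<2qs-(q-1)m^3
\end{equation}
for every $\Zp$-module $N$ placed in degree $0$ with the trivial action.

First let $N=\Fp$, and work over $\Fp$. The module $W/p=\End\overline{\St}_r$ is injective over the $r$-th Frobenius kernel of $SL(U)$. It is therefore injective over the Frobenius kernel $G_r$ of $G$, which is a subgroup of that finite group scheme. The Hochschild--Serre spectral sequence gives
\[ H^{s,t}(G,W/p)=H^{s,t}(G/G_r,(W/p)^{G_r}). \]
The coordinate ring of $G/G_r$ is $\Fp[b_1^q,\dots,b_{m-1}^q]$, and its augmentation ideal starts in degree $2q$. So the normalized cobar complex for the right-hand side is zero in the range \eqref{eq:range}.

Next let $N=\Zp$. The group $H^{s,t}(G,W)$ is finitely generated, and its reduction modulo $p$ injects into $H^{s,t}(G,W/p)$. Hence it vanishes in the same range. The claim for arbitrary $N$ follows from the universal coefficient theorem, since the range for $s+1$ contains the range for $s$.

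Finally, the elements of $R_*Z$ of degree at most $j$ form a $G$-submodule, because $B$ is connected. These submodules exhaust $R_*Z$, and their successive quotients are trivial modules in degrees $j\geq\beta$. The proposition follows from \eqref{eq:range}.
\end{proof}

\begin{cor}\label{cor:line}
Let $Z$ be bounded below, and let $\alpha\in\pi_dZ$ have $X(m)$-filtration at least $m^3$. Then $\alpha_P=0$ for $P=\St_r(\CP^m)$ and all large $r$.
\end{cor}

\begin{proof}
Choose $\beta$ as in Proposition~\ref{prop:line}. For $s\geq m^3$ we have
\[ \bigl(2qs+\beta-(q-1)m^3\bigr)-(s+d)\ \geq\ qm^3+\beta-d. \]
If $r$ is large enough to make the right-hand side positive, then $E_2^{s,s+d}$ vanishes for $Z\sma\End P$ and all $s\geq m^3$. By Lemma~\ref{lem:raise}(a), the class $\alpha_P$ lifts to $\pi_d(J^s\sma Z\sma\End P)$ for every $s$. The bottom cell of $J^s$ has dimension $s$, so this group is zero for large $s$.
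\end{proof}

\section{Collapse of the Adams--Novikov spectral sequence}\label{sec:collapse}

We will use without comment that a smash product of even complexes is an even complex, and that $(x_P)_{P'}=x_{P\sma P'}$.

\begin{proof}[Proof of Main Theorem~\ref{main:collapse}]
(a) The spectrum $Z$ is a filtered colimit of finite spectra, and the fiber of $S^0\to MU$ is the colimit of the fibers of $S^0\to X(m)$. So $\alpha$ is the image of a class $\alpha'\in\pi_*Z'$, where $Z'$ is finite and $\alpha'$ has $X(m)$-filtration at least $2$ for some $m\geq2$. Keep this $m$ fixed.

Applying Lemma~\ref{lem:raise}(b) to $R=X(m)$ a total of $m^3-2$ times, we find an even complex $P'$ such that $\alpha'_{P'}$ has $X(m)$-filtration at least $m^3$. The spectrum $Z'\sma\End P'$ is bounded below. By Corollary~\ref{cor:line}, the class $\alpha'_{P'}$ is annihilated by an even complex $P''$. Then $\alpha_{P'\sma P''}=0$.

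(b) This is Theorem~\ref{thm:Ext} for $R=MU$.

(c) Let $R=MU$, and represent $x$ by a $d_1$-cycle $u\in E_1^s$. Then $\partial u\in\pi_*(J^{s+1}\sma Z)$ has zero Hurewicz image, so it lifts to $\pi_*(J^{s+2}\sma Z)$. Since $s+2\geq2$, Lemma~\ref{lem:raise}(b) gives an even complex $P'$ such that $(\partial u)_{P'}$ lifts to $J^{s+3}\sma Z\sma\End P'$. This says that $(\partial u)_{P'}$ has Adams--Novikov filtration at least $2$ as a homotopy class of the spectrum $J^{s+1}\sma Z\sma\End P'$.

By (a), this class is annihilated by an even complex $P''$. For $P=P'\sma P''$ we get $\partial(u_P)=0$. Hence $u_P$ is the Hurewicz image of an element of $\pi_*(J^s\sma Z\sma\End P)$, whose image in $\pi_*(Z\sma\End P)$ represents $x_P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
(a) Homotopy groups and the cobar complex commute with the colimit which defines $\EE$, and every even complex occurs as $P_j$ for arbitrarily large $j$. So Main Theorem~\ref{main:collapse} has three consequences for $Z\sma\EE$. The $E_2$-page vanishes above the $1$-line, every class on the $0$- or $1$-line is represented in homotopy, and every homotopy class of filtration at least $2$ is zero. These give the exact sequence.

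(b) The module $MU_*\EE$ is a colimit of nonzero free modules along split injections, so it is nonzero and free. Thus $MU_*(Z\sma\EE)=MU_*Z\otimes_{MU_*}MU_*\EE$ vanishes if and only if $MU_*Z$ does. By (a), it vanishes if and only if $Z\sma\EE$ is contractible.

(c) The fiber $F$ of $L_n^fZ\to L_nZ$ is $MU$-acyclic \cite{RavTel,Hov}, so $F\sma\EE$ is contractible by (b). Hence every element of $\pi_*F$ is annihilated by an even complex. The remaining assertions follow from the long exact sequence of homotopy groups.
\end{proof}

We end the section with the two complements mentioned in the introduction.

\begin{prop}\label{prop:uniform}
For each $d$ there is an even complex $P$ with the following property. For every connective spectrum $Z$ and every $j\leq d$, we have $\alpha_P=0$ for all $\alpha\in\pi_jZ$ of Adams--Novikov filtration at least $2$, and $x_P$ is spherical for all primitive $x\in MU_jZ$.
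\end{prop}

\begin{proof}
Let $R=MU$. Let $F$ and $C$ be finite $d$-skeleta of $J^2$ and of the cofiber $S^0/J^2$. The map $F\to S^0$ is an element of $\pi_0DF$ of filtration at least $2$. The map $c:C\to S^0/J^2\to MU$ is a primitive of $MU_0DC$. Choose $P$ which annihilates the first and for which $c_P$ is the Hurewicz image of a map $\rho:C\to\End P$.

Since $Z$ is connective, any $\alpha$ as in the statement factors through $F\sma Z$, so $\alpha_P=0$. A primitive $x$ lifts to $\pi_j(S^0/J^2\sma Z)$, and hence to some $\tilde x\in\pi_j(C\sma Z)$. The class $(\rho\sma1_Z)\tilde x$ has Hurewicz image $x_P$.
\end{proof}

\begin{prop}\label{prop:sharp}
Let $d>0$. A class $\alpha\in\pi_dS^0$ is annihilated by an even complex if and only if its Adams--Novikov filtration is at least $2$.
\end{prop}

\begin{proof}
One direction is Main Theorem~\ref{main:collapse}(a). For the other, note that $\alpha$ has filtration at least $1$. It determines a class $e(\alpha)\in E_2^{1,d+1}(S^0)$, which vanishes exactly when the filtration is at least $2$. Rationally the cobar complex has no higher cohomology, so $e(\alpha)$ is represented by $d_1a$ for some $a\in MU_{d+1}\otimes\Q$.

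Suppose $\alpha_P=0$. Then $e(\alpha)_P=0$, so there is a matrix $\phi\in MU_{d+1}\End P$ such that $a\cdot1-\phi$ is rationally primitive. A rational primitive comes from $\pi_{d+1}\End P\otimes\Q$, and is nilpotent because its degree is positive. Hence the characteristic polynomial of $\phi$ is a power of $T-a$, and $a$ is integral over $MU_*$. As $MU_*$ is integrally closed, $a\in MU_*$ and $e(\alpha)=0$.
\end{proof}

\section{Realization of homotopy comodules}\label{sec:descent}

We begin with some formalities. Since $MU$ is an $E_\infty$-ring, the usual dictionary between coactions and descent data applies to homotopy categories of modules. Thus a homotopy coaction on $M$ amounts to an equivalence between the two extensions of $M$ to an $MU\sma MU$-module which satisfies the cocycle condition up to homotopy.

Let $M$ and $M'$ be homotopy comodules with $M$ finite. The formation of the function module $F_{MU}(M,M')$ commutes with extension of scalars, so this module inherits such a datum. As $\Gamma=MU_*MU$ is flat, $\pi_*F_{MU}(M,M')$ is then a $\Gamma$-comodule. Its primitives of degree $0$ are the maps of homotopy comodules. For $M=MU\sma X$ and $M'=MU\sma Y$, this comodule is $MU_*(DX\sma Y)$.

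\begin{proof}[Proof of Main Theorem~\ref{main:descent}]
(a) The map $f$ is a primitive of $MU_0(DX\sma Y)$, so Main Theorem~\ref{main:collapse}(c) provides $P$ and $g$. If $f$ is an equivalence, then $g$ is a homology isomorphism between finite spectra, and hence an equivalence.

(b) We first show that, up to an even factor, $M$ is a retract of a realizable homotopy comodule. For a spectrum $W$ put
\[ N_*(W)=\pi_*F_{MU}(M,MU\sma W). \]
This is a homology theory with values in $\Gamma$-comodules, and it commutes with filtered colimits. If $MU_*W'$ is free, then $N_*(W'\sma W)=MU_*W'\otimes_{MU_*}N_*(W)$. In particular $N_*(MU\sma W)=\Gamma\otimes_{MU_*} N_*(W)$ has no higher Ext groups.

Let $\iota:S^0\to MU$ be the unit, and form the fiber sequence of spectra
\[ T\xrightarrow{\ t\ }M\xrightarrow{\ \delta\ }MU\sma M,\qquad \delta=\psi-\iota\sma1. \]
The relation $\delta t=0$ says that the module map $\tilde t:MU\sma T\to M$ adjoint to $t$ is a map of homotopy comodules. Regard $\psi$ as an element of $N_0(M)$. The coassociativity relation $(1\sma\psi)\psi=(1\sma\iota\sma1)\psi$ says both that $\psi$ is primitive and that it lies in the kernel of $\delta_*:N_*(M)\to N_*(MU\sma M)$.

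There are short exact sequences of comodules
\begin{gather*}
0\to\Sigma^{-1}\operatorname{coker}\delta_*\to N_*(T)\to\ker\delta_*\to0,\\
0\to\operatorname{im}\delta_*\to N_*(MU\sma M)\to\operatorname{coker}\delta_*\to0.
\end{gather*}
By the first, the obstruction to lifting $\psi$ to a primitive of $N_0(T)$ lies in $\Ext^1(\operatorname{coker}\delta_*)$. By the second, this group injects into $\Ext^2(\operatorname{im}\delta_*)$. Both statements remain true after tensoring with $MU_*\End P'$ for an even complex $P'$. By Theorem~\ref{thm:Ext}, we can choose $P'$ so that the obstruction vanishes.

We obtain a primitive of $N_0(T\sma\End P')$ which lifts $\psi\otimes1$. It comes from a primitive of $N_0(T'\sma\End P')$ for some finite spectrum $T'$ mapping to $T$. This primitive and $\tilde t$ give maps of homotopy comodules
\[ M\sma P'\xrightarrow{\ \sigma\ }MU\sma T'\sma P'\xrightarrow{\ \tau\ }M\sma P'. \]
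The composite $\tau\sigma$ is the identity, by the counit axiom for $\psi$.

Now apply (a) to the idempotent $\sigma\tau$. It yields an even complex $P''$ and a self-map $g$ of $T'\sma P'\sma P''$ with $MU\sma g=\sigma\tau\sma1$. Let $X$ be the mapping telescope of $g$, and put $P=P'\sma P''$. The composite
\[ M\sma P\xrightarrow{\ \sigma\sma1\ }MU\sma T'\sma P\longrightarrow MU\sma X \]
is a map of homotopy comodules. It is an isomorphism on homotopy groups, since the telescope of an idempotent computes its image. The map $g$ is also idempotent on ordinary homology, so $H_*(X;\Zp)$ is a summand of $H_*(T'\sma P;\Zp)$. As $X$ is bounded below, it is finite.
\end{proof}

\begin{rem}
A map out of a free $MU$-module is determined by its effect on homotopy groups. So every $\Gamma$-comodule which is free of finite rank over $MU_*$ is $\pi_*M$ for a finite homotopy comodule $M$. This justifies the example given after Main Theorem~\ref{main:descent}.
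\end{rem}

\section{Existence of Smith--Toda complexes up to an even factor}\label{sec:ST}

Main Theorem~\ref{main:collapse} reduces the existence of a self-map with a prescribed effect, up to an even factor, to a condition in $MU$-homology.

\begin{prop}\label{prop:self}
Let $X$ be a finite spectrum and $a\in MU_*$ a homogeneous element. The following are equivalent.
\begin{enumerate}
\item[(i)] The element $a\cdot1\in MU_*(DX\sma X)$ is primitive.
\item[(ii)] For some even complex $P$ there is a map $v:\Sigma^{|a|}X\sma P\to X\sma P$ such that $MU\sma v$ is multiplication by $a$.
\end{enumerate}
\end{prop}

\begin{proof}
Main Theorem~\ref{main:collapse}(c) shows that (i) implies (ii). Conversely, (ii) shows that $(a\cdot1)\otimes1$ is primitive in $MU_*(DX\sma X)\otimes_{MU_*}MU_*\End P$. This implies (i), because the unit $MU_*\to MU_*\End P$ is a split injection of modules.
\end{proof}

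\begin{proof}[Proof of Main Theorem~\ref{main:ST}]
Let $I=(a_0,\dots,a_{n-1})$, and put
\[ MU/I=MU/a_0\sma_{MU}\dots\sma_{MU}MU/a_{n-1}. \]
Multiplication by $a_i$ is null on the module $MU/a_i$. Indeed, it vanishes on the bottom cell, so it comes from $\pi_{2|a_i|+1}(MU/a_i)$, which is zero for reasons of parity. Hence every element of $I$ acts on $MU/I$ by a null module map.

We construct, by induction on $n$, a finite spectrum $X$ and an even complex $P$ such that
\begin{equation}\label{eq:ind}
\begin{aligned}
MU\sma X&\simeq MU/I\sma P&&\text{as $MU$-modules},\\
MU_*X&\cong MU_*/I\otimes_{MU_*}MU_*P&&\text{as comodules}.
\end{aligned}
\end{equation}
For $n=0$ we take $X=P=S^0$.

Assume \eqref{eq:ind}, and let $a$ be invariant modulo $I$. The ring $MU_*(DX\sma X)$ consists of the module endomorphisms of $MU\sma X$, so $I$ annihilates its unit. The difference $\eta_L(a)-\eta_R(a)$ lies in the ideal of $\Gamma$ generated by $\eta_R(I)$. It follows that $a\cdot1$ is primitive. Proposition~\ref{prop:self} gives an even complex $P'$ and a self-map $v$ of $X\sma P'$ with $MU\sma v=a$. The pair $(X\sma P',P\sma P')$ still satisfies \eqref{eq:ind}, so the theorem holds for $I$ and $a$.

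If $a$ is not a zero divisor modulo $I$, then $v$ is injective on $MU$-homology. Its cofiber $Cv$ satisfies
\[ MU\sma Cv\simeq MU/(I,a)\sma P\sma P',\qquad MU_*Cv\cong MU_*/(I,a)\otimes_{MU_*}MU_*(P\sma P'), \]
where the second isomorphism is one of comodules. This completes the induction.
\end{proof}

\begin{cor}
For every prime $p$ and every $n\geq1$ there are an even complex $P$ and a finite spectrum $X$ of type $n$ such that
\[ BP_*X\cong BP_*/I_n\otimes_{BP_*}BP_*P \]
as comodules. They can be chosen so that $X$ has a self-map which induces multiplication by $v_n$ on $BP_*X$ and on $K(n)_*X$, and which induces zero on $K(j)_*X$ for $j\neq n$.
\end{cor}

\begin{proof}
The sequence $p,v_1,v_2,\dots$ in $MU_*$ is regular, and each term is invariant modulo its predecessors \cite[Theorem~4.3.2]{RavGreen}. Apply Main Theorem~\ref{main:ST} to $I=I_n$ and $a=v_n$. The spectra $BP$ and $K(j)$ are $MU$-modules, so the assertions about homology and about $v$ follow by base change from $MU$.

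By \eqref{eq:ind}, we have $K(j)\sma X\simeq K(j)\sma_{MU}MU/I_n\sma P$. For $j<n$ this is contractible, because $v_j$ is invertible on $K(j)$, where $v_0=p$. For $j=n$ it is not, because $I_n$ maps to zero in $K(n)_*$. So $X$ has type $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5} (1966), 21--71.

\bibitem{Ang} V.~Angeltveit, \emph{The Smith--Toda complex $V(4)$ exists for $p\geq11$}, arXiv:2610.23215.

\bibitem{BHHM} M.~Behrens, M.~Hill, M.~J. Hopkins and M.~Mahowald, \emph{On the existence of a $v_2^{32}$-self map on $M(1,4)$ at the prime $2$}, Homology Homotopy Appl. \textbf{10} (2008), 45--84.

\bibitem{BP} M.~Behrens and S.~Pemmaraju, \emph{On the existence of the self map $v_2^9$ on the Smith--Toda complex $V(1)$ at the prime $3$}, Contemp. Math. \textbf{346} (2004), 9--49.

\bibitem{BE} P.~Bhattacharya and P.~Egger, \emph{A class of $2$-local finite spectra which admit a $v_2^1$-self-map}, Adv. Math. \textbf{360} (2020), 106895.

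\bibitem{BHLS} R.~Burklund, J.~Hahn, I.~Levy and T.~M. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem{BHLM} R.~Burklund, M.~Hausmann, I.~Levy and L.~Meier, \emph{Periodicity in $G$-spectra}, arXiv:2612.04707.

\bibitem{CPSK} E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. \textbf{39} (1977), 143--163.

\bibitem{DM} D.~M. Davis and M.~Mahowald, \emph{$v_1$- and $v_2$-periodicity in stable homotopy theory}, Amer. J. Math. \textbf{103} (1981), 615--659.

\bibitem{dCP} C.~De Concini and C.~Procesi, \emph{A characteristic free approach to invariant theory}, Adv. Math. \textbf{21} (1976), 330--354.

\bibitem{DHS} E.~S. Devinatz, M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. \textbf{128} (1988), 207--241.

\bibitem{Hab} W.~J. Haboush, \emph{Reductive groups are geometrically reductive}, Ann. of Math. \textbf{102} (1975), 67--83.

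\bibitem{HS} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998), 1--49.

\bibitem{Hov} M.~Hovey, \emph{Bousfield localization functors and Hopkins' chromatic splitting conjecture}, Contemp. Math. \textbf{181} (1995), 225--250.

\bibitem{James} G.~D. James, \emph{The representation theory of the symmetric groups}, Lecture Notes in Math. 682, Springer, 1978.

\bibitem{Jan} J.~C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem{LSW} G.~Lyubeznik, A.~K. Singh and U.~Walther, \emph{Local cohomology modules supported at determinantal ideals}, J. Eur. Math. Soc. \textbf{18} (2016), 2545--2578.

\bibitem{Mit} S.~A. Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology \textbf{24} (1985), 227--246.

\bibitem{Nave} L.~S. Nave, \emph{The Smith--Toda complex $V((p+1)/2)$ does not exist}, Ann. of Math. \textbf{171} (2010), 491--509.

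\bibitem{OAI} OpenAI, \emph{Finite Smith--Toda complexes at varying primes}, preprint (2026), github.com/openai/math.

\bibitem{PS} C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973), 47--119.

\bibitem{RavGreen} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, second edition, AMS Chelsea, 2004.

\bibitem{RavOrange} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton Univ. Press, 1992.

\bibitem{RavTel} D.~C. Ravenel, \emph{Progress report on the telescope conjecture}, Adams Memorial Symposium on Algebraic Topology, vol.~2, Cambridge Univ. Press, 1992, 1--21.

\bibitem{Toda} H.~Toda, \emph{On spectra realizing exterior parts of the Steenrod algebra}, Topology \textbf{10} (1971), 53--65.

\end{thebibliography}

\end{document}
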